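\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\CO}{\mathcal O}
\newcommand{\CK}{\mathcal K}
\newcommand{\CE}{\mathcal E}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\BA}{\mathbb A}
\newcommand{\BP}{\mathbb P}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BN}{\mathbb N}
\newcommand{\bA}{\mathbf A}
\newcommand{\bO}{\mathbf O}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}

\title[]{Intersection cohomology of arc spaces and the Weyl group of an algebraic variety}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\subsection{}
Feigin, Finkelberg, Kuznetsov and Mirkovi\'c \cite{ffkm} computed the local and global intersection cohomology of the spaces of quasimaps from $\BP^1$ to a flag variety $G/B$. Up to a constant, their global generating function is
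$$\frac{e^{2\check\rho}}{\prod_{\check\theta>0}(1-qe^{\check\theta})(1-q^{-1}e^{\check\theta})}.$$
This rational function is invariant under the Weyl group. It is an Eisenstein series, and also a graded character of the Langlands dual Lie algebra. Both descriptions rely on the group $G$.

We show that the symmetry survives when the group is removed. We attach to a smooth projective variety $X$ a generalized Cartan matrix, indexed by the rulings of $X$. We prove that each ruling gives a functional equation for the series which counts curves on $X$ with intersection cohomology weights. For $G/B$ one gets the usual Cartan matrix. For a quartic del Pezzo surface one gets an affine matrix of rank $10$, and for a cubic surface an indefinite matrix of rank $27$; here rank means the number of simple roots.

\subsection{}
The main result is local. Let $k$ be a finite field, $\CO=k[[t]]$ and $\CK=k((t))$. For {\em any} smooth quasiaffine variety $U$ over $k$ we define in section 2 its {\em basic function}
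$$\Phi_U:\ U(\CK)\longrightarrow\Ql.$$
Informally, this is the trace of Frobenius on the Goresky--MacPherson extension of the constant sheaf from the arcs in $U$ to the loops in $U$. It depends on no compactification, and it does not notice subsets of codimension two.

Theorem \ref{fourier} states that if $V$ is any vector bundle on $U$ with trivialized determinant, then {\em the fiberwise Fourier transform of $\Phi_V$ is $\Phi_{V^*}$.} No group action is assumed, and nothing is assumed about the singularities of the affine closures of $U$, $V$ and $V^*$.

The global consequence is Theorem \ref{global}. Let $C$ be a curve of genus $g$ over $k$, and let $n_\alpha$ be the weighted number of quasimaps of degree $\alpha$ from $C$ to a ruled variety. Let $F$ be the class of a fiber, and $a$ the relative tangent class. Then
$$n_\alpha+c=q^{\chi}(n_{\alpha-\chi F}+c),\qquad \chi=\langle\alpha,a\rangle+2-2g,$$
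where $c$ depends only on $\alpha$ modulo $F$. The identity is exact, for all $q$, $g$ and $\alpha$. It holds whether or not the spaces of curves are irreducible or of the expected dimension.

\subsection{}
The remaining sections are arranged as follows.

Section 4 defines rulings and proves that in characteristic zero they always give a generalized Cartan matrix (Theorem \ref{cartan}).

Section 6 treats two examples. For $G/B$, Theorem \ref{fourier} yields in a few lines the $q$-analogue of the Kostant partition function found in \cite{ffkm}. For a quartic del Pezzo surface and $C=\BP^1$, the functional equations reduce every $n_\alpha$ to boundary terms, by a formula shaped like a partial theta series (Corollary \ref{quartic}).

We obtain the Weyl group symmetry only. We do not construct an action of the Kac--Moody algebra on cohomology, which would be the full analogue of section 4 of \cite{ffkm}. We also prove no estimates for $\Phi_U$, so our series are formal and we claim no asymptotic formula.

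\subsection{}
The finite dimensional models of arc spaces are due to Grinberg and Kazhdan \cite{gk} and to Drinfeld \cite{d}, whose Newton argument we repeat in \ref{newton}. The IC function of an affine variety was defined by Bouthier, Ng\^o and Sakellaridis \cite{bns}. Our function is a variant of theirs: we keep only those branches whose general member is an arc in $U$. This makes it independent of the closure.

For the basic affine space, Fourier invariance of the IC function was found by Braverman and Kazhdan \cite{bk}, by comparison with the explicit formula of \cite{ffkm}. Sakellaridis and Wang \cite{sw} proved functional equations for the IC functions of a class of spherical varieties. The use of the Fourier--Deligne transform for the functional equation of geometric Eisenstein series goes back to Laumon \cite{l2}; see also \cite{bg}. Closest to our method is the work of Sawin and Whitehead \cite{sawh} on functional equations for multiple Dirichlet series defined by perverse sheaves on configuration spaces.

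The height zeta function of a flag variety was identified with an Eisenstein series in \cite{fmt}. The Cartan matrix of a collection of {\em smooth} $\BP^1$-fibrations appears in \cite{osww}, where it serves to characterize flag varieties. By allowing singular fibers we reach varieties which are far from homogeneous.

\section{The basic function}

\subsection{}
Let $k$ have $q$ elements. For a reduced $k$-scheme $Z$ of finite type put
$$I_Z=\bigoplus_{Z'}\mathrm{IC}(Z')[-\dim Z'],$$
the sum being over the irreducible components. This complex is $\Ql$ on a dense open subset, and it commutes with smooth pullback.

Let $U$ be a smooth connected quasiaffine variety of dimension $n$. A {\em closure} of $U$ is an integral affine variety $Y$ containing $U$ as an open subset. Fix a closure $Y$ and an arc $\gamma\in Y(\CO)\cap U(\CK)$.

A {\em test ring} is a complete Noetherian local $k$-algebra with residue field $k$. For a test ring $A$, let $D(A)$ be the set of $y\in Y(A[[t]])$ which reduce to $\gamma$.

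Choose $f\in k[Y]$ vanishing on $Y-U$, with $f(\gamma)\neq0$, and put $d=\ord f(\gamma)$. For $y\in D(A)$, Weierstrass preparation writes $f(y)$ as a unit times a monic polynomial of degree $d$. Hence $y^{-1}(Y-U)$ is finite over $A$. Its image is a closed subset $\partial_y\subset\Spec A$.

\subsection{Definition}
A {\em model} of $\gamma$ consists of a scheme $Z$ of finite type, a point $z\in Z(k)$, an open subset $Z^\circ\subset Z$, and a formally smooth morphism $\pi:D\to\widehat Z_z$. We require that for every $y\in D(A)$, the preimage of $Z^\circ$ under $\pi(y):\Spec A\to Z$ be the complement of $\partial_y$.

Let $\overline{Z^\circ}$ be the reduced closure of $Z^\circ$. We put
$$\Phi_U(\gamma)=\operatorname{tr}\big(\mathrm{Fr}_z,\ I_{\overline{Z^\circ}}\big).$$
This is zero if $z\notin\overline{Z^\circ}$. For $\gamma\in U(\CK)-Y(\CO)$ we put $\Phi_U(\gamma)=0$.

In the rest of the section we show that models exist and that $\Phi_U$ is independent of all choices.

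\subsection{Lemma}
\label{newton}
{\em Given $f$ as above and $M\geq2$, there is a model with $Z=\Spec R$, a monic polynomial $p\in R[t]$ of degree $d$, and a point $\mathbf y$ of $Y$ with values in the $p$-adic completion of $R[t]$, such that:

a) $f(\mathbf y)$ is $p$ times a unit;

b) every $y\in D(A)$ is congruent modulo $p^M$ to the pullback of $\mathbf y$ under $\pi(y)$;

c) $Z^\circ$ is the set of points over which $\mathbf y$ lands in $U$;

d) if $U'$ is open, $Y_f\subset U'\subset U$, and $U-U'$ has codimension at least $2$, then the points over which $\mathbf y$ lands in $U'$ are dense in $Z^\circ$.}

{\em Proof.} If $d=0$, then $\gamma\in U(\CO)$ and $D$ is formally smooth, so we take $Z=Z^\circ=\Spec k$. Assume $d>0$.

Embed $Y$ into $\BA^n\times\BA^c$ with coordinates $(x,w)$. The generic point of $\gamma$ is a smooth point of $Y$. So, after permuting the coordinates, we can find $P=(P_1,\ldots,P_c)$ in the ideal of $Y$, and a polynomial $h_0$ multiplying this ideal into $(P)$, such that
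$$h:=h_0\det J,\qquad J=\partial P/\partial w,$$
does not vanish on $\gamma$. Let $H$ be $h_0$ times the adjugate of $J$. Then $HJ=JH=h$.

Let $p,p'$ be monic polynomials of degrees $d$ and $\ord h(\gamma)$, and put $r=(pp')^M$. Consider the scheme of tuples $(p,p',\ x\bmod rp',\ w\bmod r)$ satisfying the following conditions:
\begin{itemize}
\item modulo $r$, the elements $f(x,w)$ and $h(x,w)$ generate $(p)$ and $(p')$;
\item $(HP)(x,w)\equiv0\bmod rp'$.
\end{itemize}
Multiplying the last congruence by $J$ gives $P\equiv0\bmod r$. By Taylor's formula it follows that the congruence does not depend on the lift of $w$. The arc $\gamma$ defines a point $z$ of this scheme. Let $Z=\Spec R$ be an affine neighbourhood of $z$.

Take a point of $Z$ with values in a ring $R_1$, and work in the $pp'$-adic completion of $R_1[t]$. We claim that for each lift of $x$ there is a unique lift of $w$ with $P(x,w)=0$. Indeed, if $w_0$ is any lift, then
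$$H(x,w_0)\,P(x,w_0+r\eta)=rp'\big(\epsilon+u\eta+(r/p')Q(\eta)\big),$$
where $\epsilon$ is independent of $\eta$, $u$ is a unit, and $Q$ is a polynomial. The matrix $H(x,w_0)$ is injective, and $pp'$ divides $r/p'$. Successive approximation therefore gives a unique solution $\eta$. The resulting point lies in $Y$, because $h_0(x,w)$ is not a zero divisor.

Applied to $R_1=R$, the claim gives $\mathbf y$. Applied to test rings, it identifies $D$ with the product of $\widehat Z_z$ and the functor of deformations of the quotient of $x$ by $rp'$. So $D\to\widehat Z_z$ is formally smooth. We define $Z^\circ$ by c), and a) and b) hold by construction.

To prove d), take a $\bar k$-point $z_1$ of $Z^\circ$. The claim lifts it to a map $y_1$ from a finite union of formal discs to $U$. On each disc choose \'etale coordinates on $U$, and translate $y_1$ by a variable vector $(\epsilon_1,\ldots,\epsilon_n)$. This is a deformation over $A=\bar k[[\epsilon_1,\ldots,\epsilon_n]]$. By Weierstrass preparation it gives a map $\Spec A\to Z$ centered at $z_1$.

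On each disc the map $\Spec A[[t]]\to U$ is flat, so the preimage of $U-U'$ has dimension at most $n-1$. This preimage lies in $\{f=0\}$, hence is finite over $A$. So it misses the generic fiber, and d) follows. $\Box$

\subsection{Lemma}
{\em The number $\Phi_U(\gamma)$ does not depend on the model.}

{\em Proof.} We follow \cite{bns}. Let $(Z,\pi)$ and $(Z',\pi')$ be two models. Since $\pi$ and $\pi'$ are formally smooth, for some $m$ there is a map
$$\sigma:\ S=\widehat Z_z\times\widehat\BA^m\longrightarrow D$$
over $\widehat Z_z$ such that $\pi'\sigma$ is surjective on tangent spaces.

The map $\pi'\sigma$ is formally smooth. To see this, let $A'\to A$ be a small extension, let $s\in S(A)$, and let $s'$ be a lift of $\pi'\sigma(s)$ to $A'$. Smoothness of $\pi'$ lifts $\sigma(s)$ to $D(A')$. Applying $\pi$ shows that $s$ lifts to $S(A')$. The image of this lift differs from $s'$ by a tangent vector, which can be corrected.

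Thus $\Spec\CO_S$ maps to $Z$ and to $Z'$ by regular morphisms. The preimages of $\overline{Z^\circ}$ and $\overline{Z'^\circ}$ coincide, since each is the reduced closure of the complement of $\partial_\sigma$. So the completed local rings of $\overline{Z^\circ}$ and $\overline{Z'^\circ}$ become isomorphic after adjoining formal variables. By Artin's theorem (\cite{a}, 2.6), pointed schemes of finite type with isomorphic completions have a common pointed \'etale neighbourhood. The two stalks are therefore isomorphic as Frobenius modules. $\Box$

\subsection{Proposition}
\label{basic}
{\em a) $\Phi_U$ does not depend on the closure $Y$, and it equals $1$ on $U(\CO)$.

b) If $U'\subset U$ is open with complement of codimension at least $2$, then $\Phi_{U'}$ is the restriction of $\Phi_U$.

c) If a linear algebraic group $G$ acts on $U$, then $\Phi_U$ is $G(\CO)$-invariant.}

{\em Proof.} a) Any two closures are dominated by a third, so consider a map of closures $Y'\to Y$. The preimage of $U$ is $U$. Hence $k[Y']$ is generated over $k[Y]$ by finitely many fractions $a_j/f^e$.

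Take the model of Lemma \ref{newton} with $M\geq e$. Let $Z'\subset Z$ be defined by the congruences $a_j(\mathbf y)\equiv0\bmod p^e$. This closed subscheme contains $Z^\circ$. If $\gamma\notin Y'(\CO)$, then $z\notin Z'$, and both definitions give zero. If $\gamma\in Y'(\CO)$, its deformation functor in $Y'$ is $\pi^{-1}(Z')$. So $(Z',Z^\circ)$ is a model for $Y'$, and it has the same $\overline{Z^\circ}$.

For $\gamma\in U(\CO)$ a point is a model.

b) Use the same closure for $U$ and $U'$, choose $f$ vanishing on $Y-U'$, and apply Lemma \ref{newton} d).

c) Choose $Y$ stable under $G$. An element of $G(\CO)$ identifies the deformation functors and preserves the sets $\partial_y$. $\Box$

\section{Fourier transform}

\subsection{}
\label{fourier}
Let $V$ be a vector bundle of rank $r$ on $U$, with a nowhere vanishing section $\mathrm{vol}$ of $\det V$. The total spaces of $V$ and $V^*$ are smooth and quasiaffine, so they have basic functions.

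For $\gamma\in U(\CK)$ the fiber $V_\gamma$ is a $\CK$-vector space. We normalize its Haar measure so that a basis with exterior product $\mathrm{vol}$ spans a lattice of volume $1$. Fix a nontrivial character $\psi:k\to\Ql^\times$.

{\bf Theorem.} {\em For every $\gamma\in U(\CK)$, the restriction of $\Phi_V$ to $V_\gamma$ is locally constant with compact support, and
$$\int_{V_\gamma}\Phi_V(v)\,\psi\big(\Res\langle\xi,v\rangle dt\big)\,dv=\Phi_{V^*}(\xi)\qquad\text{for all }\xi\in V_\gamma^*.$$}

The proof is given in \ref{lattice}--\ref{end}. We place models of all the points of $V_\gamma$ in a single vector bundle over a model of $\gamma$, and models of all the points of $V^*_\gamma$ in the dual bundle.

\subsection{}
\label{lattice}
Choose $Y$ and $f$ so that $V$ has a basis $e_1,\ldots,e_r$ over $Y_f$. Choose $e\geq1$ such that, in this basis,
$$f^e\CO_U^r\subset V\subset f^{-e}\CO_U^r.$$
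The same inclusions then hold for $V^*$.

Choose global sections $\xi_b=f^{-e}\sum_ja_{bj}e_j^*$ which generate $V^*$ and include the sections $f^ee_j^*$. Choose generators of $V$ in the same way. By Proposition \ref{basic} a) we may enlarge $k[Y]$ so that it contains the coefficients of both systems.

Let $Y_V$ be the spectrum of the algebra generated by $k[Y]$ and the $\xi_b$. It is a closure of $V$, in which $V$ is the preimage of $U$. Define $Y_{V^*}$ likewise. If $\gamma\notin Y(\CO)$, both sides of the Theorem vanish, so assume $\gamma\in Y(\CO)$.

Let $y\in D(A)$, and let $p$ be the Weierstrass polynomial of $f(y)$. Since $p$ is not a zero divisor, the arcs in $Y_V$ over $y$ form the module
$$L_y=\{v\in A[[t]][p^{-1}]^r:\ \xi_b(v)\in A[[t]]\text{ for all }b\}.$$
It lies between $p^eA[[t]]^r$ and $p^{-e}A[[t]]^r$. Inside the latter it is cut out by the congruences
\begin{equation}
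\label{cong}
\sum_ja_{bj}(y)\,p^ev_j\equiv0\bmod p^{2e}.
\end{equation}

\subsection{}
Take the model $Z$ of Lemma \ref{newton}, with $M$ large. Let $E$ be the vector bundle on $Z$ with fiber $(p^{-e}k[t]/p^ek[t])^r$. Let $\Lambda\subset E$ be defined by (\ref{cong}) with $y=\mathbf y$, and let $\Lambda^\circ$ be its restriction to $Z^\circ$.

Let $v\in L_\gamma$. A deformation of $v$ in $Y_V$ consists of three things: a deformation $y$ of $\gamma$; a deformation in $\Lambda$, over $\pi(y)$, of the class of $v$; and an arbitrary deformation of the quotient of $v$ by $p^e$. Hence $(\Lambda,\Lambda^\circ)$, pointed at the class of $v$, is a model of $v$.

It follows that $\Phi_V|_{V_\gamma}$ is supported on $t^{-de}\CO^r$ and is invariant under translation by $t^{de}\CO^r$. On the quotient $E_z(k)$ it is the trace function $\phi$ of $I_{\overline{\Lambda^\circ}}$. This proves the first assertion of the Theorem.

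The sum of the residues at the roots of $p$ identifies $E$ with its dual $E^*$. The same construction for $V^*$ gives a closed subscheme $\Lambda'\subset E^*$ and a trace function $\phi'$ on $E_z^*(k)$.

\subsection{Lemma}
\label{perp}
{\em Write $e_1\wedge\ldots\wedge e_r=\varepsilon\cdot\mathrm{vol}$, and put $\rho=der+\ord\varepsilon(\gamma)$. After shrinking $Z$ around $z$, the restrictions of $\Lambda$ and $\Lambda'$ to $Z^\circ_{\mathrm{red}}$ are vector subbundles. They are the annihilators of each other, and the first has rank $\rho$.}

{\em Proof.} At a geometric point of $Z^\circ$ the map $\mathbf y$ sends a finite union of formal discs to $U$. The fiber of $\Lambda$ there is the image in $E$ of the lattice $\mathbf y^*V$. The fiber of $\Lambda'$ is the image of the dual lattice $\mathbf y^*V^*$. So the two fibers are the annihilators of each other. The first has dimension $der+\nu$, where $\nu$ is the total order of $\varepsilon(\mathbf y)$ on the discs.

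The integer $\nu$ is defined at every point of $Z$, and we claim that it is locally constant. Since $\varepsilon$ is a unit on $Y_f$, both $f^m\varepsilon$ and $f^m\varepsilon^{-1}$ lie in $k[Y]$ for some $m$. Their total orders $md+\nu$ and $md-\nu$ are the coranks of multiplication operators on $k[t]/p^{2m}$. So both are upper semicontinuous, and the claim follows. At $z$ we have $\nu=\ord\varepsilon(\gamma)$, because $M$ is large.

Finally, $\Lambda$ and $\Lambda'$ are kernels of maps of vector bundles. Such a kernel is a subbundle when the base is reduced and the rank is constant. $\Box$

\subsection{}
\label{end}
We use the following properties of the Fourier--Deligne transform for a vector bundle $E$ over an arbitrary base of finite type (\cite{l1}, \S\S1.2--1.3).
\begin{itemize}
\item It commutes with base change, and on trace functions it is the finite Fourier transform, up to sign.
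\item It is an equivalence between the categories of perverse sheaves on $E$ and on $E^*$.
\item Up to shift, it takes the constant sheaf on a subbundle of rank $\rho$ to the constant sheaf $\Ql(-\rho)$ on the annihilator.
\end{itemize}

Let $Z_1$ be an irreducible component of $Z^\circ$. The IC sheaf of the closure of $\Lambda|_{Z_1}$ is simple, so its transform is simple. By Lemma \ref{perp}, over the smooth locus of $Z_1$ this transform is a shift of $\Ql(-\rho)$ on $\Lambda'$. Hence it is the IC sheaf of the closure of $\Lambda'|_{Z_1}$, twisted by $-\rho$.

The number $\rho$ is the same for all components. Summing over them and taking traces over $z$, we obtain
$$\sum_{v\in E_z(k)}\phi(v)\,\psi\big(\Res\langle\xi,v\rangle dt\big)=q^\rho\phi'(\xi).$$
No sign occurs, as one sees over the smooth locus of each $Z_1$. The lattice $t^{de}\CO^r$ has volume $q^{-\rho}$, so this is the required formula for $\xi\in t^{-de}\CO^r$. For all other $\xi$ both sides vanish. Theorem \ref{fourier} is proved. $\Box$

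\subsubsection{Corollary}
\label{selfdual}
{\em Let $V$ have rank $2$ and carry a symplectic form $\omega$. Then on every fiber $\Phi_V$ is fixed by the Fourier transform with kernel $\psi(\Res\omega(w,v)dt)$.} $\Box$

\section{Rulings and the Cartan matrix}

\subsection{}
In this section the ground field is arbitrary. Let $X$ be a smooth projective variety. We call an open subset {\em big} if its complement has codimension at least $2$.

{\bf Definition.} A {\em ruling} of $X$ consists of a smooth connected scheme $S$ of finite type with affine diagonal, a vector bundle $\CE$ of rank $2$ on $S$, and an isomorphism between big open subsets of $X$ and $\BP(\CE)$.

The scheme $S$ {\em need not be separated}. This is what allows reducible fibers.

A ruling identifies $\Pic X$ with $\Pic\BP(\CE)$. Put $N=\Hom(\Pic X,\BZ)$. Let $F\in N$ be the class of a fiber, and let $a\in\Pic X$ be the class of the relative tangent bundle. Since $\langle F,a\rangle=2$, we have a reflection
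$$s(\alpha)=\alpha-\langle\alpha,a\rangle F.$$

\subsubsection{Example}
\label{conic}
Let $X\to\BP^1$ be a conic bundle surface with a section, whose singular fibers are pairs of lines defined over the ground field. Let $S$ be the projective line with its critical values doubled, one copy for each line. Over each copy, contract the other line. The resulting $\BP^1$-bundles glue to a bundle $\BP(\CE)$ over $S$.

The complement of the nodes in $X$ embeds into $\BP(\CE)$ with finite complement. So this is a ruling, and $a=-K_X-2F$.

\subsection{Theorem}
\label{cartan}
{\em Over an algebraically closed field of characteristic zero, consider rulings of $X$ with pairwise different families of general fibers. Then $a_{ij}=\langle F_i,a_j\rangle$ is a generalized Cartan matrix. Its Weyl group acts on $N$ through the reflections $s_i$.}

{\em Proof.} Let $T_j\subset T_X$ be the tangent line bundle of the $j$-th ruling. It is a subbundle on a big open subset. A general fiber $F_i$ avoids any prescribed subset of codimension $2$, and its normal bundle is trivial. For $j\neq i$ the map from $T_j|_{F_i}$ to this normal bundle is nonzero. Hence $a_{ij}\leq0$.

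Suppose that $a_{ij}=0$. Then the image of $T_j|_{F_i}$ is a constant line, so $T_j$ descends to a line field on $S_i$. Thus $T_i$ and $T_j$ span a foliation of rank $2$.

Remove a subset of codimension $2$, so that this foliation is regular and both projections are smooth. A general leaf is then a smooth algebraic surface which contains complete general fibers $F_i$ and $F_j$. Let them meet in $m$ points. The second projection maps the leaf smoothly onto a rational curve. Its restriction to $F_i$ has degree $m$, and the ramification divisor is the divisor of zeros of the map from $T_j|_{F_i}$ to the normal bundle of $F_i$ in the leaf. By the Hurwitz formula, $-a_{ij}=2m-2$. By symmetry $-a_{ji}=2m-2$, so $a_{ji}=0$.

Finally, if $a_{ij}a_{ji}\leq3$, then $N\otimes\mathbb Q$ is the direct sum of the span of $F_i,F_j$ and the common kernel of $a_i,a_j$. So $s_i$ and $s_j$ satisfy the required Coxeter relation. $\Box$

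\subsection{}
\label{torsor}
From now on assume that $\Pic X$ is free of finite rank. Put $T=\Hom(\Pic X,\mathbb G_m)$, and let $U\to X$ be the universal torsor. Its functions of weight $L\in\Pic X$ are the sections of $L$. The variety $U$ is smooth and quasiaffine.

Given a ruling, we have $\Pic X=\Pic S\oplus\BZ$. Let $B\to S$ be the universal torsor of $S$. It is quasiaffine as well. Indeed, since the diagonal of $S$ is affine, the complement of an affine open subset of $S$ is a divisor. So $B$ is covered by affine open subsets, each of which is the nonvanishing locus of a function.

Let $V$ be the pullback of $\CE$ to $B$. The universal torsor of $\BP(\CE)$ is the complement of the zero section in $V$. The cocharacter $F$ of $T$ acts by scaling the fibers of $V$. The tautological trivialization of $\det\CE$ on $B$ gives a symplectic form $\omega$ on $V$, and
\begin{equation}
\label{weight}
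\omega(\tau v,\tau w)=a(\tau)\,\omega(v,w)\qquad(\tau\in T).
\end{equation}

The varieties $U$ and $V$ have a common big open subset. Over a finite field, Proposition \ref{basic} b) shows that $\Phi_U=\Phi_V$ on its $\CK$-points. So by Corollary \ref{selfdual}, {\em the single function $\Phi_U$ is fixed by the Fourier transforms of all the rulings of $X$.}

\section{Functional equations}

\subsection{}
\label{count}
We return to the finite field $k$. Let $C$ be a smooth projective geometrically connected curve of genus $g$, with function field $K$, adeles $\bA$, and integral adeles $\bO$.

The definition of the basic function does not involve the choice of a uniformizer. So we have a basic function at each place of $C$. Let $\Phi$ be their product, a function on $U(\bA)$. Define $\deg:T(\bA)\to N$ by letting $\langle\deg\tau,L\rangle$ be the degree of the divisor of the idele $L(\tau)$.

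For $\Sigma\subset X(K)$ and $\alpha\in N$ put
\begin{equation}
\label{n}
n_\alpha(\Sigma)=\frac1{|T(k)|}\sum_{\tau}\ \sum_{u}\Phi(\tau u).
\end{equation}
Here $\tau$ runs over the classes of degree $\alpha$ in $T(\bA)/T(K)T(\bO)$, and $u$ runs over the points of $U(K)$ lying over $\Sigma$.

The sum is finite. There are finitely many $\tau$, and if $\Phi(\tau u)\neq0$, then the homogeneous coordinates of $u$ are sections of line bundles determined by $\tau$.

The nonzero terms of (\ref{n}) correspond to quasimaps of degree $\alpha$ from $C$ to $X$. Each ordinary map is counted with weight $1$. A general quasimap is counted with the product of the IC traces at its points of defect.

For a ruling and a subset $\Sigma\subset\BP(\CE)(K)$ we define $n_\alpha(\Sigma)$ by the same formula, using $\Phi_V$. By \ref{torsor} the two definitions agree on the common open subset of $X$ and $\BP(\CE)$.

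\subsection{}
\label{global}
Fix a ruling and a subset $\Sigma_0\subset S(K)$. Let $\Sigma$ be its preimage in $\BP(\CE)(K)$. Let $c_\alpha$ be the sum (\ref{n}) with $u$ running over the points of the zero section of $V$ above $\Sigma_0$. It depends only on $\alpha$ modulo $F$. Put
$$\chi(\alpha)=\langle\alpha,a\rangle+2-2g,\qquad s\cdot\alpha=\alpha-\chi(\alpha)F,$$
$$\CZ_\Sigma=\sum_{\alpha\in N}q^{\langle\alpha,K_X\rangle/2}\,n_\alpha(\Sigma)\,e^\alpha.$$

{\bf Theorem.} {\em a) For every $\alpha\in N$,
$$n_\alpha(\Sigma)+c_\alpha=q^{\chi(\alpha)}\big(n_{s\cdot\alpha}(\Sigma)+c_\alpha\big).$$

b) On each coset of $\BZ F$ the series $(1-qe^F)(1-q^{-1}e^F)\CZ_\Sigma$ has finitely many terms. The resulting rational functions satisfy
$$\CZ_\Sigma=e^{(2g-2)F}\,s(\CZ_\Sigma).$$}

{\em Proof.} a) Choose a nonzero rational differential on $C$. At each place write it as $\delta_x\,dt_x$. This defines an idele $\delta$, whose divisor has degree $2g-2$, and a character $\Psi$ of $\bA/K$.

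Fix $\tau$ of degree $\alpha$ and $b\in B(K)$. By Theorem \ref{fourier}, $\varphi(v)=\Phi(\tau v)$ is a Schwartz function on $V_b(\bA)$; at almost all places it is the characteristic function of the standard lattice. For the product of the measures of \ref{fourier}, Poisson summation reads
$$\sum_{v\in V_b(K)}\varphi(v)=q^{2-2g}\sum_{w\in V_b(K)}\widehat\varphi(w),\qquad
\widehat\varphi(w)=\int\varphi(v)\Psi(\omega(w,v))\,dv.$$
Substitute $\tau v$ for $v$ in the integral, and use (\ref{weight}) and Corollary \ref{selfdual}. This gives
$$\widehat\varphi(w)=q^{\langle\alpha,a\rangle}\,\Phi(\tau'w),\qquad\tau'=F\big(\delta/a(\tau)\big)\,\tau.$$
The map $\tau\mapsto\tau'$ is an involution of $T(\bA)/T(K)T(\bO)$, and it takes degree $\alpha$ to degree $s\cdot\alpha$. Summing over $\tau$, and over $b$ above $\Sigma_0$, proves a).

b) Only finitely many pairs (class of $\tau$ modulo scalings, point $b$) contribute to a given coset. For each of them the support in $V_b(\bA)$ is compact. Hence $n_{\alpha+mF}(\Sigma)=0$ for $m\ll0$. By a) we then have
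$$n_{\alpha+mF}(\Sigma)=c_\alpha\big(q^{\chi(\alpha)+2m}-1\big)\qquad\text{for }m\gg0.$$
Since $\langle F,K_X\rangle=-2$, this gives the first assertion.

Again by a), the coefficient of $e^{\alpha+mF}$ in $\CZ_\Sigma-e^{(2g-2)F}s(\CZ_\Sigma)$ is a fixed linear combination of $q^m$ and $q^{-m}$, for all $m\in\BZ$. Such a series is annihilated by $(1-qe^F)(1-q^{-1}e^F)$. This gives the second assertion. $\Box$

\subsubsection{Corollary}
\label{surface}
{\em Let $X$ be a surface. For every ruling, $\CZ_{X(K)}$ differs from a series satisfying Theorem \ref{global} by a finite signed sum of Euler products.}

{\em Proof.} Take $\Sigma_0=S(K)$. The sets $X(K)$ and $\BP(\CE)(K)$ differ by finitely many $k$-points. The contribution of a point with lift $u$ is a sum over $\tau\in T(\bA)/T(\bO)$ with coefficients $\Phi(\tau u)$, and this sum factors over the places. $\Box$

\section{Examples}

\subsection{}
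Let $G$ be split, semisimple and simply connected, with set of simple coroots $I$. Let $X$ be its flag variety, so that $U$ is the basic affine space. The minimal parabolic subgroups give rulings, for which $F_i$ and $a_i$ are the simple coroots and the simple roots.

By Proposition \ref{basic} c), $\Phi_U$ takes a constant value $\phi(\alpha)$ on $t^\alpha U(\CO)$. We have $\phi(0)=1$, and $\phi(\alpha)=0$ unless $\alpha\in\BN[I]$. Let $|\alpha|$ be the height of $\alpha$, and put $\Gamma=\sum_\alpha\phi(\alpha)q^{-|\alpha|}e^\alpha$.

{\bf Proposition.} $\Gamma=\prod_{\check\theta>0}(1-q^{-1}e^{\check\theta})^{-1}$.

This is the formula of \cite{ffkm}, Theorem 3.1, at the level of traces. We derive it here to show that it follows from Fourier invariance alone.

{\em Proof.} Fix $i\in I$ and $b\in B(\CO)$. In the fiber of $V$ over $t^\alpha b$ consider the lattices $L_\beta=t^\beta V_b(\CO)$, for $\beta\in\alpha+\BZ i$. On this fiber
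$$\Phi_V=\sum_\beta\big(\phi(\beta)-\phi(\beta-i)\big)\,1_{L_\beta}.$$
By (\ref{weight}), the Fourier transform of $1_{L_\beta}$ is $q^{-\langle\beta,a_i\rangle}1_{L_{s_i\beta}}$. So Corollary \ref{selfdual} says that $(1-q^{-1}e^i)\Gamma$ is $s_i$-invariant.

The reflection $s_i$ permutes the other positive coroots. Therefore $\Gamma\prod_{\check\theta>0}(1-q^{-1}e^{\check\theta})$ is invariant under the whole Weyl group. It is supported in $\BN[I]$, which contains no nonzero orbit. Hence it equals $1$. $\Box$

\subsection{}
Let $X$ be a split del Pezzo surface. By \ref{conic} every pencil of conics is a ruling, and in any characteristic
$$a_{ij}=2-2\,F_i\cdot F_j.$$
\begin{itemize}
\item In degree $5$ there are five pencils, and the type is $A_1^5$.
\item In degree $4$ there are ten pencils. They form five pairs with $F+F'=-K_X$, and the type is $(A_1^{(1)})^5$.
\item In degree $3$ the pencils correspond to the $27$ lines. For $i\neq j$ we have $a_{ij}=-2$ if the lines meet, and $a_{ij}=0$ otherwise. The type is indefinite.
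\item In degrees $2$ and $1$ there are $126$ and $2160$ pencils.
\end{itemize}
Corollary \ref{surface} gives one functional equation for each pencil.

\subsection{}
\label{quartic}
Let $X$ have degree $4$, and let $C=\BP^1$. Write $n_\alpha=n_\alpha(X(K))$. For a pencil $F$, let $c^F_\alpha$ be the zero section term of \ref{global} with $\Sigma_0=S(K)$. Let $\epsilon^F_\alpha=n_\alpha-n_\alpha(\BP(\CE)(K))$ be the coefficient contributed by the Euler products of \ref{surface}. Define the boundary term
$$b^F_\alpha=(q^{\chi(\alpha)}-1)\,c^F_\alpha+\epsilon^F_\alpha-q^{\chi(\alpha)}\epsilon^F_{s\cdot\alpha}.$$
It involves only the base of the pencil and finitely many points.

Fix $\alpha$, and fix a pair of pencils with $F_0+F_1=-K_X$. Then $a_0+a_1=0$. We number the pair so that $\langle\alpha,a_0\rangle\geq0$, and we read the index of $F_j$ modulo $2$. Put
$$\chi=\langle\alpha,a_0\rangle+2,\qquad\alpha_0=\alpha,\qquad\alpha_{j+1}=\alpha_j-(\chi+4j)F_j.$$

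{\bf Corollary.} {\em We have
$$n_\alpha=\sum_{j}q^{\,j\chi+2j(j-1)}\,b^{F_j}_{\alpha_j},$$
where the sum is over those $j\geq0$ for which $2j\chi+4j(j-1)\leq\langle\alpha,-K_X\rangle$.}

{\em Proof.} Let $\chi_0,\chi_1$ be the functions of \ref{global} for the two pencils. Their sum is $4$, and each changes sign under its own reflection. By induction, the function of the pencil $F_j$ takes the value $\chi+4j$ at $\alpha_j$. So Theorem \ref{global} gives
$$n_{\alpha_j}=b^{F_j}_{\alpha_j}+q^{\chi+4j}\,n_{\alpha_{j+1}}.$$
We also have $\langle\alpha_j,-K_X\rangle=\langle\alpha,-K_X\rangle-2j\chi-4j(j-1)$. As soon as this number is negative, $n_{\alpha_j}=0$, because $-K_X$ is generated by its sections. $\Box$

\begin{thebibliography}{99}

\bibitem{a} M. Artin, {\em Algebraic approximation of structures over complete local rings}, Publ. Math. IHES {\bf 36} (1969), 23--58.

\bibitem{bns} A. Bouthier, B. C. Ng\^o, Y. Sakellaridis, {\em On the formal arc space of a reductive monoid}, Amer. J. Math. {\bf 138} (2016), 81--108.

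\bibitem{bg} A. Braverman, D. Gaitsgory, {\em Geometric Eisenstein series}, Invent. Math. {\bf 150} (2002), 287--384.

\bibitem{bk} A. Braverman, D. Kazhdan, {\em On the Schwartz space of the basic affine space}, Selecta Math. {\bf 5} (1999), 1--28.

\bibitem{d} V. Drinfeld, {\em On the Grinberg--Kazhdan formal arc theorem}, arXiv:math/0203263.

\bibitem{ffkm} B. Feigin, M. Finkelberg, A. Kuznetsov, I. Mirkovi\'c, {\em Semiinfinite flags. II. Local and global intersection cohomology of quasimaps' spaces}, Amer. Math. Soc. Transl. Ser. 2 {\bf 194} (1999), 113--148.

\bibitem{fmt} J. Franke, Yu. Manin, Yu. Tschinkel, {\em Rational points of bounded height on Fano varieties}, Invent. Math. {\bf 95} (1989), 421--435.

\bibitem{gk} M. Grinberg, D. Kazhdan, {\em Versal deformations of formal arcs}, Geom. Funct. Anal. {\bf 10} (2000), 543--555.

\bibitem{l1} G. Laumon, {\em Transformation de Fourier, constantes d'\'equations fonctionnelles et conjecture de Weil}, Publ. Math. IHES {\bf 65} (1987), 131--210.

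\bibitem{l2} G. Laumon, {\em Faisceaux automorphes li\'es aux s\'eries d'Eisenstein}, in: Automorphic forms, Shimura varieties, and $L$-functions, vol. I, Academic Press, 1990, 227--281.

\bibitem{osww} G. Occhetta, L. Sol\'a Conde, K. Watanabe, J. Wi\'sniewski, {\em Fano manifolds whose elementary contractions are smooth $\BP^1$-fibrations: a geometric characterization of flag varieties}, Ann. Sc. Norm. Super. Pisa {\bf 17} (2017), 573--607.

\bibitem{sw} Y. Sakellaridis, J. Wang, {\em Intersection complexes and unramified $L$-factors}, J. Amer. Math. Soc. {\bf 35} (2022), 799--910.

\bibitem{sawh} W. Sawin, I. Whitehead, {\em Functional equations of axiomatic multiple Dirichlet series, Weyl groupoids, and quantum algebra}, arXiv:2507.08662.

\end{thebibliography}

\end{document}
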